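# Mixtures of Gaussians from Truncated Samples, in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give the first polynomial-time algorithm for learning a high-dimensional Gaussian mixture from truncated samples. A draw from the mixture is observed only when it lands in a measurable set $S\subseteq\mathbb R^d$, which is available through a membership oracle. Suppose that the mixture has a fixed number of components and that each contributes a constant amount of mass to $S$. We then recover the whole mixture, with its parameters, to accuracy $\varepsilon$ in time $\mathrm{poly}(d,1/\varepsilon)$. The means and covariances are arbitrary, the components need not be separated, and $S$ need not have any structure. No such algorithm was known even for two components with identity covariance. We also prove that truncation shrinks the total variation distance between two such mixtures by at most a factor independent of the dimension.

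## 1 Introduction

Data often come from a population with several subgroups, and are often recorded only when they pass some filter. Measurements of blood cells are a standard example. Several cell types are present, and the instrument reports only the cells within its range [MJ88, LS12]. The first feature is usually modeled by a mixture of Gaussians. The second is *truncation*: we see the draws that fall in a set $S$, and learn nothing about the others, not even their number.

Both problems were studied in the 1890s, by Pearson and Galton respectively, and each now has an efficient solution. Mixtures of a fixed number of Gaussians can be learned in polynomial time [MV10, BS10]. Daskalakis, Gouleakis, Tzamos and Zampetakis [DGTZ18] showed that a single Gaussian can be learned in polynomial time under truncation to any set of constant mass, given a membership oracle for the set.

The combination has remained open. Nagarajan and Panageas [NP20] analyzed the infinite-sample EM algorithm for $\frac12\mathcal N(\mu,\Sigma)+\frac12\mathcal N(-\mu,\Sigma)$ with known $\Sigma$. They proved global convergence in one dimension and for rotation-invariant sets, and found spurious fixed points already for a rectangle in the plane. A gradient method for two components is studied in [NPP+23]. Tai and Aragam [TA23] ask whether Gaussian mixtures can be learned from truncated or censored data. They answer the question for censored univariate mixtures with known common variance, bounded means and bounded $S$.

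In this paper we answer it in every dimension, for unknown and unequal covariances and for arbitrary sets. Write $F_S$ for the distribution $F$ conditioned on $S$. We measure error by the transportation distance $W$ between mixtures, in which moving a unit of weight from one Gaussian to another costs their Hellinger distance.

**Theorem 1.** *For every $k\ge1$ and $\alpha>0$ there is an algorithm with the following guarantee. Let $F=\sum_{i=1}^k w_iN_i$ be a mixture of Gaussians on $\mathbb R^d$, and let $S$ be a measurable set with $w_iN_i(S)\ge\alpha$ for all $i$. Given $\varepsilon\in(0,1)$, samples from $F_S$ and a membership oracle for $S$, the algorithm returns a mixture $\hat F$ of at most $k$ Gaussians such that, with probability at least $0.99$,*
$$d_{\rm TV}(\hat F,F)\le W(\hat F,F)\le\varepsilon .$$
*It uses $O_{k,\alpha}\big(d^{\,a(k,\alpha)}+(d/\varepsilon)^{b(k)}\big)$ samples, queries and time, where the exponents depend only on the arguments shown.*

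In particular, every $N_i$ is within Hellinger distance $\varepsilon/\alpha$ of a component of $\hat F$. For small $\varepsilon$, this determines its mean in Mahalanobis distance, and its covariance in relative Frobenius distance, up to $O(\varepsilon/\alpha)$. An exponent growing with $k$ is needed by statistical query algorithms even when $S=\mathbb R^d$ [DKS17].

For $k=1$ our hypothesis is that of [DGTZ18]. For $k>1$ it forces the weights to be at least the constant $\alpha$, and we do not obtain polynomial time for vanishing weights. Our second result holds for all weights and shows that truncation is statistically almost free.

**Theorem 2.** *Let $F,F'$ be mixtures of $k$ Gaussians, each of which gives $S$ probability at least $\alpha$. Then*
$$d_{\rm TV}(F,F')\le C(k,\alpha)\,d_{\rm TV}(F_S,F'_S).$$
*If $S$ is known and computation is unrestricted, $O_{k,\alpha}(d^2\varepsilon^{-2}\log(2/\varepsilon))$ samples from $F_S$ suffice to learn $F$ to total variation distance $\varepsilon$ with probability $0.99$.*

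A single untruncated Gaussian already requires $\Omega(d^2/\varepsilon^2)$ samples [DMR20]. The dependence on $\alpha$, however, must deteriorate as $k$ grows.

**Theorem 3.** *For every $k$ there is $c>0$ such that, for all $\alpha<c$, learning $F$ to total variation distance $c$ under the hypotheses of Theorem 1 requires $c\,\alpha^{-(4k-2)}$ samples. This holds even when $d=1$, all variances equal $1$, and $S$ is a known interval.*

**Overview of the Techniques.** Theorems 1, 2 and 3 are proved in Sections 3, 4 and 5. The key idea of [DGTZ18] is that a polynomial cannot be small on most of a set of constant Gaussian mass. A convex loss therefore stays strongly convex under any truncation, provided the current estimate gives $S$ constant mass.

The likelihood of a mixture is not convex, so we apply this idea to a linear model that approximates the mixture. The model consists of the functions $\sum_jp_jG_j$, where the $G_j$ are current estimates of the components and the $p_j$ are polynomials. We extend anti-concentration to these sums (Lemma 5), which makes least squares on $S$ strongly convex. The fitted function is then accurate outside $S$ as well. We sample from it and pass the samples to a robust learner for *untruncated* mixtures. This produces better estimates $G_j$, and we repeat. The accuracy improves because the $G_j$ move, while the degree stays fixed. This is why the running time is polynomial.

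The iteration needs a starting point of small constant accuracy. List-decoding gives only Gaussians that overlap the true components slightly. We close this gap with a unique continuation lemma (Lemma 7): a function with geometrically convergent polynomial approximations is determined, to any constant accuracy, by its moments on $S$ up to a constant degree. Both lemmas are proved by restricting to a random circle, which removes all dependence on $d$.

**Related work.** Much recent work treats a single Gaussian, or an exponential family, truncated to an unknown but structured set [KTZ19, LMZ24, LSSW26, GA26]. Smooth truncated densities are extrapolated in [DKTZ21], using polynomials whose degree grows with the accuracy. Robust learners for mixtures [LM21, BDJ+22] tolerate the deletion of a small fraction of the data, and their error depends on that fraction. Here most of the data may be deleted, and the error must tend to zero.

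We use the algorithms of [IK22, DKK+17, BDJ+22] as black boxes. Several ideas in our proofs also have earlier sources. Liu and Moitra [LM21, LM22] use sums of polynomials times Gaussians as hypotheses, and eliminate components by differential operators. Elimination also underlies [Kho91, Naz93]. Random circles come from the argument of Maurey and Pisier [Pis86], and Kane applied them to polynomials [Kan11]. The search for a gap between scales follows [MV10]. Section 4 uses Bautin's ideal of Taylor coefficients, in the manner of [FY97].

## 2 Preliminaries

**Notation.** Gaussians are nondegenerate and are identified with their densities. We write $\|g\|_1=\int|g|\,dx$ and $\|h\|_{s,G}=(\mathbb E_G|h|^s)^{1/s}$. The orthogonal projection onto polynomials of degree at most $m$ in $L^2(G)$ is $\Pi_m$. It extends to $L^s(G)$ for $s>1$. Positive constants $c,C$ may change from line to line. They never depend on $d$, $\varepsilon$, $S$ or the particular Gaussians, and we do not try to make them explicit.

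**Distances.** Let $\mathrm{BC}(G,N)=\int\sqrt{GN}$. The Hellinger distance is $d_H=\sqrt{2-2\,\mathrm{BC}}$, and $1-\mathrm{BC}\le d_{\rm TV}\le d_H$. Hence $d_{\rm TV}\le W$ for mixtures. For nonnegative nonzero $u,v$ with $\int v\ge1$,
$$d_{\rm TV}\big(u/\|u\|_1,\;v/\|v\|_1\big)\le\|u-v\|_1. \tag{1}$$
For Gaussians $G_j$ and $q=\sum_jG_j$, the Cauchy–Schwarz inequality gives
$$\int\frac{(\sum_jh_jG_j)^2}{q}\le\sum_j\|h_j\|_{2,G_j}^2. \tag{2}$$

**Random Circles.** For independent $X,Y\sim\mathcal N(0,I)$, put $X_\theta=X\cos\theta+Y\sin\theta$. Each $X_\theta$ is standard Gaussian. If $p$ has degree $r$, then $p(X_\theta)$ is a trigonometric polynomial of degree at most $r$. If a set $U$ has Gaussian measure $a$, the fraction of $\theta\in[0,2\pi]$ with $X_\theta\in U$ has mean $a$. Therefore
$$\mathbb P\big[\text{this fraction is at least }t\big]\ge a-t. \tag{3}$$

**Model of Computation.** Real arithmetic, Gaussian draws and oracle calls have unit cost. The imported algorithms and the convex programs also depend polynomially on the bit length of the input and the parameters. We suppress this dependence.

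Suppose an estimator has error at most $\delta$, in a computable metric, with probability $0.8$. We can *amplify* it to error $3\delta$ with probability $1-\zeta$, by running it $O(\log(1/\zeta))$ times and returning an output within $2\delta$ of a majority.

### 2.1 Useful Results from Analysis and Robust Statistics

**Theorem 4** (Hypercontractivity [Nel73] and anti-concentration [CW01]). *Let $G$ be a Gaussian and $p\neq0$ a polynomial of degree at most $r$, where $r\ge1$. Then $\|p\|_{s,G}\le(s-1)^{r/2}\|p\|_{2,G}$ for $s\ge2$. Consequently $\|p\|_{2,G}\le3^r\|p\|_{1,G}$, and $\mathbb E_G\exp(c|p|/\|p\|_{2,G})\le2$ if $r\le2$. Moreover, for all $t>0$,*
$$G\big(|p|\le t\|p\|_{2,G}\big)\le Cr\,t^{1/r}.$$

Let $P_tu(x)=\mathbb E\,u(e^{-t}x+\sqrt{1-e^{-2t}}\,Y)$ be the Ornstein–Uhlenbeck semigroup. It is symmetric, and multiplies Hermite polynomials of degree $\ell$ by $e^{-\ell t}$.

**Theorem 5** ([Nel73]; [Ste70, Chapter III]). *Let $1<s<2$ and $G=\mathcal N(0,I)$. If $e^{2t}\ge1/(s-1)$, then $\|P_tu\|_{2,G}\le\|u\|_{s,G}$. Also, $P_t$ extends to a holomorphic family of contractions of $L^s(G)$ on a sector $|\arg z|<\vartheta$, where $\vartheta>0$ depends only on $s$.*

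**Theorem 6** (List-decoding [IK22]). *For every $a>0$ there are $\beta>0$ and an algorithm with running time $O_a(d^{O_a(1)})$ that does the following. Its input is an i.i.d. sample of size $O_a(d^{O_a(1)})$ from a Gaussian $N$, in which an adversary has replaced up to a $1-a$ fraction of the points. It returns $O_a(1)$ Gaussians. With probability $0.99$, one of them is within total variation distance $1-\beta$ of $N$.*

**Theorem 7** (Robust mean estimation [DKK+17]). *Let $P$ be a distribution on $\mathbb R^D$ with covariance at most $\sigma^2I$, and let $\eta$ be below an absolute constant. Given $\sigma$, $\eta$ and samples from a distribution within total variation distance $\eta$ of $P$, one can find the mean of $P$ up to Euclidean error $O(\sigma\sqrt\eta)$, in time $\mathrm{poly}(D/\eta)$ and with probability $0.9$.*

**Theorem 8** (Robust parameter recovery [BDJ+22, Section 1.2]). *Let $F$ be a mixture of $k$ Gaussians. Given $\tau$ and samples from a distribution within total variation distance $\tau$ of $F$, one can find in time $(d/\tau)^{O_k(1)}$ a mixture $\hat F$ of at most $k$ Gaussians for which the following holds with probability $0.9$. Apart from components of total weight $\tau'=O_k(\tau^{\Omega_k(1)})$, the components of $F$ split into groups, one for each component of $\hat F$. That component is within total variation distance $\tau'$ of every member of its group, and its weight is within $\tau'$ of the weight of the group.*

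Since $d_H\le\sqrt{2d_{\rm TV}}$, this conclusion implies $W(\hat F,F)\le C_k\tau^{c_k}$. We reserve the symbol $c_k>0$ for this exponent.

### 2.2 Three Elementary Lemmas

**Lemma 1** (Overlapping Gaussians). *Let $G,N,N'$ be Gaussians, $Q=\log(N/G)$ and $\beta>0$.*

*(a) $d_H(G,N)^2\le C\,\mathrm{Var}_G(Q)$.*

*(b) If $\mathrm{BC}(G,N)\ge\beta$, then $\|Q\|_{2,G}\le C_\beta\,d_H(G,N)$. When $G=\mathcal N(0,I)$ and $N=\mathcal N(\mu,I+A)$, the same bound holds for $|\mu|+\|A\|_F$.*

*(c) If $\mathrm{BC}(G,N)\ge\beta$, then $\mathbb E_Ge^{zQ}\le2$ for $z\in[-\kappa,1+\kappa]$, where $\kappa=\kappa(\beta)\in(0,1)$. Hence $N(U)\le2\,G(U)^{\kappa/2}$ for every measurable $U$.*

*(d) If $\mathrm{BC}(G,N)\ge\beta$ and $\mathrm{BC}(G,N')\ge\beta$, then $\mathrm{BC}(N,N')\ge\beta'$, where $\beta'=\beta'(\beta)\in(0,\beta]$.*

*Proof.* By affine invariance, take $G=\mathcal N(0,I)$ and $N=\mathcal N(\mu,\mathrm{diag}(\lambda_i))$. Then
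$$-\log\mathrm{BC}=\sum_i\Big[\frac12\log\frac{1+\lambda_i}{2\sqrt{\lambda_i}}+\frac{\mu_i^2}{4(1+\lambda_i)}\Big],$$
$$\mathrm{Var}_GQ=\sum_i\Big[\frac12\Big(\frac1{\lambda_i}-1\Big)^2+\frac{\mu_i^2}{\lambda_i^2}\Big],\qquad-\mathbb E_GQ=\frac12\sum_i\Big[\frac{1+\mu_i^2}{\lambda_i}-1+\log\lambda_i\Big].$$
If all $\lambda_i$ lie in a fixed compact subset of $(0,\infty)$, each of these quantities is within constant factors of $|\mu|^2+\sum_i(\lambda_i-1)^2$. This happens when $\mathrm{Var}_GQ\le1/8$, and also when $\mathrm{BC}\ge\beta$. Parts (a) and (b) follow from $d_H^2\le-2\log\mathrm{BC}\le d_H^2/\mathrm{BC}$ and $d_H^2\le2$.

For (c), Hölder's inequality covers $z\in[0,1]$. Part (b) bounds $Q$ in $L^2(G)$ and, by symmetry, in $L^2(N)$. Theorem 4 then covers the two ends of the interval, because $\mathbb E_Ge^{(1+t)Q}=\mathbb E_Ne^{tQ}$. Another use of Hölder's inequality bounds $N(U)$.

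For (d), let $Q'=\log(N'/G)$. Jensen's inequality gives $\mathrm{BC}(N,N')=\mathbb E_Ge^{(Q+Q')/2}\ge e^{\mathbb E_G(Q+Q')/2}$, and we apply (b). ∎

**Lemma 2** (A Net with a Gap). *Let $L\ge2$, $\delta>0$ and $4\delta^{L^{-n}}\le1$. Given at most $n$ Gaussians, one can compute a subfamily and a radius $\gamma\in[\delta,4\delta^{L^{-n}}]$ with two properties. The members of the subfamily are at pairwise Hellinger distance at least $\gamma^{1/L}$. Every Gaussian within $\delta$ of the original family is within $\gamma$ of the subfamily.*

*Proof.* Start with $\gamma=\delta$. While two members are closer than $\gamma^{1/L}$, delete one of them and replace $\gamma$ by $\gamma+\gamma^{1/L}\le2\gamma^{1/L}$. The covering property is preserved. By induction, $\gamma\le4\delta^{L^{-s}}$ after $s<n$ deletions. ∎

**Lemma 3** (Smallness of Holomorphic Functions). *Let $\Omega\subseteq\mathbb C$ be open and connected, and let $I\subset\Omega$ be a compact real interval. For all $K,t,\lambda'>0$ there is $\lambda>0$ with the following property. If $u$ is holomorphic on $\Omega$ with $|u|\le K$, and $|u|\le\lambda$ on a subset of $I$ of measure $t$, then $|u|\le\lambda'$ on $I$.*

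*Proof.* Take counterexamples with $\lambda\to0$. By Montel's theorem, a subsequence converges locally uniformly, and its limit is not identically zero. The limit vanishes on the limit superior of the corresponding subsets, which has measure at least $t$. This contradicts the identity theorem. ∎

## 3 Iterated Extrapolation for Learning Truncated Mixtures

Throughout this section $F$ and $S$ satisfy the hypotheses of Theorem 1. We set
$$f=\frac F{F(S)}=\sum_ia_iN_i,\qquad1\le\sum_ia_i\le\frac1\alpha .$$
The samples have density $f1_S$, and our goal is to approximate $f$ on all of $\mathbb R^d$. The proof has four steps.

1. Section 3.1 shows that a sum of polynomials times separated Gaussians cannot be small on $S$.
2. Section 3.2 approximates $f$ to any constant accuracy.
3. Section 3.3 turns an approximation of $f$ into a mixture, and shows how to halve the error of a mixture.
4. Section 3.4 assembles the algorithm.

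### 3.1 Strong Convexity for Sums of Polynomials Times Gaussians

We first work on a circle. Here trigonometric polynomials are real, $\|\cdot\|$ is the supremum norm on $[0,2\pi]$, and a prime denotes $d/d\theta$. Say that $h$ has *type $(n,r)$* if
$$h=p_0+\sum_{j=1}^np_je^{Q_j},$$
where the $p_j$ and $Q_j$ are trigonometric polynomials of degree at most $r$ and $2$, respectively. The last term is eliminated by passing to
$$\tilde h=(p_n'+p_nQ_n')\,h-p_nh'. \tag{4}$$
Indeed, $\tilde h$ has type $(n-1,2r+2)$, with exponents $Q_1,\dots,Q_{n-1}$ and first term
$$\tilde p_0=p_n'p_0-p_np_0'+Q_n'p_np_0 .$$
We need two claims, which are proved in the Appendix.

**Claim 1.** *A function of type $(n,r)$ that is not identically zero has at most $Z(n,r)$ zeros in $[0,2\pi)$, for some finite $Z(n,r)$.*

**Claim 2.** *If $\|Q_n'\|\ge\Delta$ with $\Delta\in(0,1]$, then $\|\tilde p_0\|\ge c(r)\,\Delta^{4r+2}(1+\|Q_n'\|)\,\|p_n\|\,\|p_0\|$.*

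The next lemma requires no upper bound on the $p_j$ or the $Q_j$. This is what allows arbitrary means and covariances.

**Lemma 4** (Anti-concentration on a Circle). *Let $h$ have type $(n,r)$, with $\|Q_j'\|\ge\Delta$ for all $j$, where $\Delta\in(0,1]$. If $|h|\le\lambda$ on a $t$ fraction of $[0,2\pi]$, where $\lambda,t>0$, then*
$$\|p_0\|\le C(n,r,t)\,\Delta^{-4(2^n-1)(r+2)}\,\lambda .$$

*Proof.* We use induction on $n$. For $n=0$ and $p_0\ne0$, apply Lemma 3 with $\lambda'=1/2$ to $p_0/\|p_0\|$, which is bounded by $C(r)$ on the strip $|\mathrm{Im}\,\theta|<1$.

Let $n\ge1$. We may assume $p_n\ne0$. Every function $h-y$ with $y\in\mathbb R$ has type $(n,r)$. The area formula and Claim 1 give
$$\int_{\{|h|\le\lambda\}}|h'|\,d\theta=\int_{-\lambda}^\lambda\#\{\theta:h(\theta)=y\}\,dy\le2\lambda Z(n,r).$$
By Markov's inequality, both $|h|\le\lambda$ and $|h'|\le C\lambda$ hold on a $t/2$ fraction of the circle. On that set, (4) and $\|p_n'\|\le r\|p_n\|$ give
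$$|\tilde h|\le C(1+\|Q_n'\|)\,\|p_n\|\,\lambda .$$
The induction hypothesis, applied to $\tilde h$, yields
$$\|\tilde p_0\|\le C\Delta^{-4(2^{n-1}-1)(2r+4)}(1+\|Q_n'\|)\,\|p_n\|\,\lambda .$$
Compare this with Claim 2 and cancel $(1+\|Q_n'\|)\|p_n\|$. The lemma follows, since $4r+2+4(2^{n-1}-1)(2r+4)\le4(2^n-1)(r+2)$. ∎

**Lemma 5** (Strong Convexity under Truncation). *Let $G_1,\dots,G_n$ be Gaussians with $G_j(S)\ge\alpha$ and pairwise Hellinger distances at least $\Delta\in(0,1]$. Let $g=\sum_jp_jG_j$ with $\deg p_j\le r$. Then*
$$\|g1_S\|_1\ge c(n,r,\alpha)\,\Delta^{E}\max_j\|p_j\|_{2,G_j},\qquad E=2^{n+1}(r+2).$$

*Proof.* Suppose that the maximum is positive and attained at $j=1$. Choose coordinates in which $G_1=\mathcal N(0,I)$. With $Q_j=\log(G_j/G_1)$, put
$$h=g/G_1=p_1+\sum_{j\ge2}p_je^{Q_j}.$$
Take any $\lambda>2\|g1_S\|_1/\alpha$. Markov's inequality gives $G_1(S\cap\{|h|>\lambda\})\le\alpha/2$, so $G_1(|h|\le\lambda)\ge\alpha/2$. By (3), with probability at least $\alpha/4$ we have $|h(X_\theta)|\le\lambda$ on an $\alpha/4$ fraction of the circle.

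By Lemma 1(a), the polynomial $Q_j(X)-Q_j(Y)$ has $L^2$ norm at least $c\Delta$. Theorem 4 shows that, with probability at least $1-\alpha/8$,
$$|p_1(X)|\ge c\|p_1\|_{2,G_1}\qquad\text{and}\qquad|Q_j(X)-Q_j(Y)|\ge c\Delta\quad\text{for all }j\ge2 .$$
Fix $X,Y$ for which both events occur. Since $X_0=X$ and $X_{\pi/2}=Y$, the derivative of each $Q_j(X_\theta)$ has supremum at least $c\Delta$. Lemma 4 now gives $c\|p_1\|_{2,G_1}\le|p_1(X_0)|\le C\Delta^{-E}\lambda$. ∎

### 3.2 Initialization by Unique Continuation

At the start we only have Gaussians $G$ that overlap the components $N$. The ratio $N/G$ need not lie in $L^2(G)$, so we use a substitute for its Hermite expansion.

**Definition 1.** For $M>0$ and $\rho\in(0,1)$, the class $\mathcal A_G(M,\rho)$ consists of the pointwise sums $h=\sum_{\ell\ge0}p_\ell$ of real polynomials with $\deg p_\ell\le2\ell$ and $\|p_\ell\|_{1,G}\le M\rho^\ell$.

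These series converge almost everywhere. Choose $\nu\in(0,1)$ with $9^\nu\rho<1$, and define $s\in(1,2)$ by $1/s=1-\nu/2$. By Hölder's inequality and Theorem 4,
$$\|p_\ell\|_{s,G}\le\|p_\ell\|_{1,G}^{1-\nu}\,\|p_\ell\|_{2,G}^{\nu}\le M(9^\nu\rho)^\ell . \tag{5}$$
So the series also converge geometrically in $L^s(G)$.

**Lemma 6** (Expansion of a Density Ratio). *If $\mathrm{BC}(G,N)\ge\beta$, then $N/G\in\mathcal A_G(2,\rho)$ for some $\rho=\rho(\beta)<1$.*

*Proof.* Take $Q$ and $\kappa$ from Lemma 1(c). Let $\omega$ map the unit disc conformally onto the strip $-\kappa<\mathrm{Re}\,z<1+\kappa$, with $\omega(0)=0$ and $\omega'(0)>0$. By symmetry, $\omega$ is real and increasing on $(-1,1)$. Thus $\rho=\omega^{-1}(1)\in(0,1)$. Expand
$$e^{\omega(w)Q(x)}=\sum_{\ell\ge0}b_\ell(x)\,w^\ell .$$
Since $\omega(0)=0$, the coefficient $b_\ell$ is a real polynomial of degree at most $\ell$ in $Q$. Cauchy's formula and Lemma 1(c) give $\|b_\ell\|_{1,G}\le2t^{-\ell}$ for every $t\in(0,1)$, and hence $\|b_\ell\|_{1,G}\le2$. Now set $w=\rho$. ∎

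**Lemma 7** (Unique Continuation from Truncated Moments). *For all $M,\alpha,\tau>0$ and $\rho\in(0,1)$ there are $m$ and $\eta>0$, independent of $d$, with the following property. If $G(S)\ge\alpha$, $h\in\mathcal A_G(M,\rho)$ and $\|\Pi_m(h1_S)\|_{2,G}\le\eta$, then $\|h\|_{1,G}\le\tau$.*

*Proof.* Take $G=\mathcal N(0,I)$. Every choice below depends only on $M,\rho,\alpha,\tau$.

Each Fourier coefficient of $p_\ell(X_\theta)$ is at most $V_\ell=\frac1{2\pi}\int_0^{2\pi}|p_\ell(X_\theta)|\,d\theta$ in modulus, and $\mathbb EV_\ell\le M\rho^\ell$. Choose $b>0$ with $e^{2b}\rho<1$. Almost surely, $\theta\mapsto h(X_\theta)$ extends holomorphically to $|\mathrm{Im}\,\theta|<b$, where it is bounded by
$$V=\sum_\ell(4\ell+1)e^{2b\ell}V_\ell .$$
Using (5), fix $M_1$ such that $\mathbb EV\le M_1$ and $\|h\|_{s,G}\le M_1$.

*Step 1: if $\|h1_S\|_{1,G}$ is small enough, then $\|h\|_{1,G}\le\tau$.* We claim that for all $t,\lambda'>0$ there is $\lambda>0$ such that
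$$G(|h|\le\lambda')^2\ge G(|h|\le\lambda)-2t. \tag{6}$$
By (3) and Markov's inequality, the following has probability at least the right side of (6): $V\le M_1/t$, and $|h(X_\theta)|\le\lambda$ on a $t$ fraction of the circle. For a suitable $\lambda$, Lemma 3 then gives $|h|\le\lambda'$ on the entire circle. The circle contains the independent points $X$ and $Y$, which proves (6).

Fix $\tau'\in(0,1)$. Define $y_0=\alpha/2$ and $y_{i+1}=\sqrt{(y_i-2t)_+}$. As $t\to0$ we have $y_j\to(\alpha/2)^{2^{-j}}$. We can therefore choose $j$, and then $t$, so that $y_j\ge1-\tau'$. Set $\lambda_j=\tau'$, and obtain $\lambda_{j-1},\dots,\lambda_0$ successively from (6).

If $\|h1_S\|_{1,G}\le\alpha\lambda_0/2$, then $G(|h|\le\lambda_0)\ge y_0$. By (6), $G(|h|\le\lambda_i)\ge y_i$ for every $i\le j$. Hence $G(|h|>\tau')\le\tau'$, and
$$\|h\|_{1,G}\le\tau'+M_1(\tau')^{1-1/s}.$$
This is at most $\tau$ when $\tau'$ is small.

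*Step 2: small moments force $\|h1_S\|_{1,G}$ to be small.* Let $u=h1_S$, let $\psi$ be $h$ clipped to $[-1,1]$, and fix $\zeta>0$. With $\theta=\arccos e^{-t}$, Cauchy's estimate for the derivative gives
$$\|\psi-P_t\psi\|_{1,G}\le\mathbb E|h(X_0)-h(X_\theta)|\le M_1\theta/b .$$
Also $|\psi-P_t\psi|\le2$ and $\|u\|_{s,G}\le M_1$. By Hölder's inequality, we can fix $t_1\in(0,1)$ with $|\mathbb E_G[u(\psi-P_{t_1}\psi)]|\le\zeta$.

By Theorem 5, the function $\Lambda(z)=\mathbb E_G[\psi P_zu]$ is holomorphic and bounded by $M_1$ on a fixed sector. Define $t_0$ by $e^{2t_0}=1/(s-1)$, so that $\|P_{t_0}u\|_{2,G}\le M_1$. For $t\ge t_0+1$, splitting the Hermite expansion at degree $m$ gives
$$|\Lambda(t)|\le\|P_tu\|_{2,G}\le\eta+e^{-m}M_1 .$$
Apply Lemma 3 on $I=[t_1,t_0+2]$. For large $m$ and small $\eta$, it gives $|\Lambda(t_1)|\le\zeta$. By the symmetry of $P_{t_1}$,
$$\mathbb E_G\min(u^2,|u|)=\mathbb E_G[u\psi]\le2\zeta .$$
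Thus $\|u\|_{1,G}\le\sqrt{2\zeta}+2\zeta$. Choose $\zeta$ so that this is at most $\alpha\lambda_0/2$, and apply Step 1. ∎

**Lemma 8** (Initialization). *Fix $\tau>0$, and let implied constants depend on $k,\alpha,\tau$. In time $O(d^{O(1)})$ and with probability $0.999$, one can find $g=\sum_{j=1}^nh_jG_j$ with $\|g-f\|_1\le\tau$. Here the $G_j$ are Gaussians, the $h_j$ are polynomials, and $n$, $\deg h_j$ and $\|h_j\|_{2,G_j}$ are $O(1)$.*

*Proof.* There are $O(1)$ randomized steps, and we run each with a sufficiently small constant failure probability.

*Finding references.* For each $i$ we have $\int\min(F_S,N_i)\ge w_iN_i(S)\ge\alpha$. So a sample from $F_S$ can be coupled with a sample from $N_i$ in such a way that, with high probability, an $\alpha/2$ fraction of the points agree. Run Theorem 6 several times with $a=\alpha/2$, and merge the lists. We obtain at most $n_0=O(1)$ Gaussians, such that each $N_i$ has $\mathrm{BC}\ge\beta_0$ with one of them, for a constant $\beta_0>0$.

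By Lemma 1(c), such a member $G$ satisfies $G(S)\ge\alpha_0:=(\alpha/2)^{2/\kappa(\beta_0)}$. Use the oracle to estimate every $G(S)$ within $\alpha_0/4$, and discard the members whose estimate is below $3\alpha_0/4$. The useful members survive, and all survivors satisfy $G(S)\ge\alpha_0/2$.

*Separating the references.* We use a threshold $\xi(\beta)>0$ that is specified below. Start with $\beta=\beta_0$. While two members have $\mathrm{BC}>\xi(\beta)$, delete one of them and replace $\beta$ by $\beta'(\min\{\beta,\xi(\beta)\})$. By Lemma 1(d), every $N_i$ still has $\mathrm{BC}\ge\beta$ with some member.

At the end, $\beta$ is one of $n_0$ predetermined constants. We have references $G_1,\dots,G_n$ and an unknown map $\pi:[k]\to[n]$ with
$$\mathrm{BC}(N_i,G_{\pi(i)})\ge\beta,\qquad\mathrm{BC}(G_j,G_l)\le\xi(\beta)\quad(j\ne l).$$
Write $f=\sum_jh_j^*G_j$, where $h_j^*=\sum_{\pi(i)=j}a_iN_i/G_j$ may be zero. By Lemma 6, $h_j^*\in\mathcal A_{G_j}(M,\rho)$ with $M=2/\alpha$ and $\rho=\rho(\beta)$. Take $m$ and $\eta$ from Lemma 7 for the class $\mathcal A(5M,\rho)$, mass $\alpha_0/2$ and accuracy $\tau/n_0$.

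*Estimating moments.* Fix $j$. Let $\Phi$ be the vector of orthonormal Hermite polynomials for $G_j$ of degree at most $m$. Set $Th=\mathbb E_{G_j}[\Phi h1_S]$, so that $|Th|=\|\Pi_m(h1_S)\|_{2,G_j}$.

Let $x\sim F_S$ have hidden component label $i$. The random vector $\Phi(x)1\{\pi(i)=j\}$ has mean $Th_j^*$. Its second moment in a unit direction $v$ is at most $\mathbb E_{G_j}[h_j^*\langle v,\Phi\rangle^2]$. By Hölder's inequality, Lemma 1(c) and Theorem 4, this is at most a constant $\sigma^2(\alpha,\beta,m)$.

We observe instead the vector $\Phi(x)1\{J(x)=j\}$, where $J(x)=\arg\max_lG_l(x)$. Since $G_l(G_{l'}\ge G_l)\le\mathrm{BC}(G_l,G_{l'})$, we have $G_l(J\ne l)\le n_0\xi(\beta)$ for every $l$. By Lemma 1(c), the two vectors differ with probability at most
$$\sum_ia_iN_i\big(J\ne\pi(i)\big)\le\frac2\alpha\big(n_0\xi(\beta)\big)^{\kappa(\beta)/2}.$$
For a given $\beta$, the numbers $m,\eta,\sigma$ do not depend on $\xi(\beta)$. We choose $\xi(\beta)$ so small that Theorem 7, after amplification, returns $\hat b$ with $|\hat b-Th_j^*|\le\eta/10$.

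*Extrapolating.* Hölder's inequality and Theorem 4 give $|Th|\le C\|h\|_{s,G_j}$. By (5), there is a constant $m'$ such that the partial sum $h^\circ$ of the expansion of $h_j^*$ over $\ell\le m'$ satisfies $|Th^\circ-Th_j^*|\le\eta/10$. From $O(d^{O(1)})$ draws from $G_j$ and the oracle, we compute two approximations.

- An empirical $L^1$ norm $\|\cdot\|_{\rm emp}$, within a factor $2$ of $\|\cdot\|_{1,G_j}$ on all polynomials of degree at most $2m'$. If this space has dimension $D$ and we use $D'$ draws, symmetrization and contraction bound the expected uniform error over its $L^2$ unit ball by $4\sqrt{D/D'}$. Theorem 4 converts this into a relative error.
- A linear map $\hat T$ with $|\hat Tp-Tp|\le\eta/10$ for all $p\in\mathcal A_{G_j}(4M,\rho)$ of degree at most $2m'$. These polynomials have bounded $L^2$ norm, so it suffices to estimate the matrix of $T$ entry by entry.

Now solve the convex quadratic program
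$$\min\Big|\hat T\sum_{\ell\le m'}p_\ell-\hat b\Big|^2\quad\text{subject to}\quad\deg p_\ell\le2\ell,\quad\|p_\ell\|_{\rm emp}\le2M\rho^\ell,$$
and set $h_j=\sum_\ell p_\ell$. The expansion of $h^\circ$ is feasible and has residual at most $3\eta/10$. Hence $h_j\in\mathcal A_{G_j}(4M,\rho)$ and $|T(h_j-h_j^*)|\le\eta/2$. Since $h_j-h_j^*\in\mathcal A_{G_j}(5M,\rho)$, Lemma 7 gives $\|h_j-h_j^*\|_{1,G_j}\le\tau/n_0$. Summing over $j$ completes the proof. ∎

### 3.3 Halving the Error with Polynomials of Fixed Degree

In this subsection constants may depend on $k$ and $\alpha$.

**Lemma 9** (Rounding to a Mixture). *Let $g=\sum_{j\le n}h_jG_j$, where $n$ and $K=\sum_j\|h_j\|_{2,G_j}^2$ are $O(1)$. Suppose that $\|g-f\|_1\le\tau\le1/4$. With $O((d/\tau)^{O_k(1)})$ operations and evaluations of $g$, one can find a mixture $\hat F$ of at most $k$ Gaussians such that $W(\hat F,F)\le C_k\tau^{c_k}$ with probability $0.999$.*

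*Proof.* Let $q=\sum_jG_j$ and $\bar g=\min\{g_+,Kq/\tau\}$. By (2),
$$\|g_+-\bar g\|_1\le\frac\tau K\int\frac{g^2}q\le\tau .$$
As $f\ge0$, we get $\|\bar g-f\|_1\le2\tau$. By (1), the normalization of $\bar g$ is within total variation distance $2\tau$ of $F$. Rejection sampling from $q/n$ generates this distribution, with acceptance probability at least $\tau/(2nK)$. Apply Theorem 8 to these samples and amplify. ∎

**Lemma 10** (Refinement). *There is $\delta_0=\delta_0(k,\alpha)>0$ with the following property. Given $\delta\le\delta_0$ and a mixture $\hat F$ of at most $k$ Gaussians with $W(\hat F,F)\le\delta$, one can find another such mixture within distance $\delta/2$ of $F$. The procedure succeeds with probability $1-\zeta$ and takes time $O((d/\delta)^{O_k(1)}\log(1/\zeta))$.*

*Proof.* Set $L=2^{k+5}$ and $R=\lceil4L^k/c_k\rceil$. Both depend only on $k$. We take $\delta_0$ small enough for each estimate below.

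*References.* Keep the components of $\hat F$ of weight at least $\alpha/k$. Each is within Hellinger distance $k\delta/\alpha$ of some $N_i$, and so gives $S$ mass at least $\alpha/2$. Conversely, in an optimal transport plan each $N_i$ sends weight at least $\alpha/k$ to a single component. That component is kept, and is within $k\delta/\alpha$ of $N_i$.

Apply Lemma 2 to the kept components. We obtain $G_1,\dots,G_n$ with pairwise distances at least $\Delta=\gamma^{1/L}$, such that each $N_i$ is within $\gamma$ of some $G_{\pi(i)}$. The radius satisfies
$$\delta\le\gamma\le4(k\delta/\alpha)^{L^{-k}}. \tag{7}$$

*Approximation.* Let $Q_i=\log(N_i/G_{\pi(i)})$. Lemma 1(b) gives $\|Q_i\|_{2,G_{\pi(i)}}\le C\gamma$. The difference between $e^{Q_i}$ and $\sum_{\ell<R}Q_i^\ell/\ell!$ is at most $|Q_i|^Re^{|Q_i|}$ in modulus. By Theorem 4, its $L^2(G_{\pi(i)})$ norm is at most $C\gamma^R$. Therefore
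$$f=\sum_j(p_j^*+e_j)G_j,\qquad\deg p_j^*\le2R,\quad\|p_j^*\|_{2,G_j}\le C,\quad\|e_j\|_{2,G_j}\le C\gamma^R. \tag{8}$$

*The loss.* For polynomials $p_j$ of degree at most $2R$, let $v$ list their coefficients in the orthonormal Hermite bases of the respective $G_j$. Write $g_v=\sum_jp_jG_j$, and let $v^*$ correspond to the $p_j^*$. With $q=\sum_jG_j$, define
$$\mathcal L(v)=\int_S\frac{g_v^2}q-2\,\mathbb E_{F_S}\Big[\frac{g_v}q\Big]=v^TAv-2b^Tv .$$
In Lemma 5 with $r=2R$ we have $E\le2^{k+3}R$, so $\Delta^{2E}\ge\gamma^{R/2}$. It follows that
$$v^TAv\ge\frac1k\|g_v1_S\|_1^2\ge c\,\gamma^{R/2}|v|^2. \tag{9}$$
On the other hand, for every unit vector $v$, (2) and (8) give
$$v^T(b-Av^*)=\int_S\frac{g_v\sum_je_jG_j}q\le C\gamma^R. \tag{10}$$

*Estimation.* Write $g_v/q=\langle v,\Psi\rangle$. Each coordinate of $\Psi$ has the form $\phi\,G_j/q$, for a normalized Hermite polynomial $\phi$. Hence $\int q\Psi_l^4\le\mathbb E_{G_j}\phi^4\le C$. Also $\int f^2/q\le C$ by (2) and (8), and so $\int f\Psi_l^2\le C$.

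The entries of $A=n\,\mathbb E_{q/n}[\Psi\Psi^T1_S]$ and $b=\mathbb E_{F_S}\Psi$ are therefore means of variables with bounded variance. Using $O((d/\delta)^{O(R)})$ draws, queries and samples, we obtain empirical versions with $\|\hat A-A\|_F\le\gamma^R$ and $|\hat b-b|\le\gamma^R$, with probability $0.99$.

Let $\hat v=\hat A^{-1}\hat b$. By (9), $\|\hat A^{-1}\|\le C\gamma^{-R/2}$. Together with (10), this gives
$$|\hat v-v^*|\le\|\hat A^{-1}\|\,|\hat b-\hat Av^*|\le C\gamma^{R/2}.$$
So $|\hat v|\le C$, and $\|g_{\hat v}-f\|_1\le C\gamma^{R/2}$ on the whole space.

*Rounding.* By Lemma 9, (7) and the choice of $R$, we obtain a mixture whose distance from $F$ is at most
$$C\gamma^{c_kR/2}\le C\gamma^{2L^k}\le C\delta^2\le\delta/6 .$$
Amplification in the metric $W$ finishes the proof. ∎

### 3.4 Analysis of the Full Algorithm – Proof of Theorem 1

> **Algorithm 1. Iterated Extrapolation.**
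>
> 1. Choose a constant $\tau\le1/4$ for which the error in Lemma 9 is at most $\delta_0$.
> 2. Compute $g$ by Lemma 8, and round it to $\hat F$ by Lemma 9. Set $\delta=\delta_0$.
> 3. For $t=1,2,\dots$, as long as $\delta>\varepsilon$: update $\hat F$ by Lemma 10 with $\zeta=2^{-t}/1000$, and halve $\delta$.
> 4. Return $\hat F$.

We stop any subroutine that exceeds its time bound. All steps succeed with probability at least $0.997$. In that case $W(\hat F,F)\le\delta$ holds throughout, so the output has error at most $\varepsilon$.

Step 2 works at an accuracy that depends only on $k$ and $\alpha$, and costs $O_{k,\alpha}(d^{\,a(k,\alpha)})$. Step 3 has $O(\log(1/\varepsilon))$ rounds, each using polynomials whose degree depends only on $k$. Its total cost is $O_{k,\alpha}((d/\varepsilon)^{b(k)})$. This proves Theorem 1. ∎

## 4 Truncation Preserves Total Variation – Proof of Theorem 2

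Lemma 5 requires separated Gaussians. Nearby Gaussians can cancel to high order, so we need a polynomial approximation whose error is small *relative to* what survives the cancellation.

**Lemma 11** (Signed Clusters Are Nearly Polynomials). *For every $n$ there are $r$, $C$ and $\gamma_0>0$ with the following property. Let $N_1,\dots,N_n$ be within Hellinger distance $\gamma\le\gamma_0$ of $G$, and let $h=\sum_iy_iN_i/G$ with arbitrary real $y_i$. Then*
$$\|h-\Pi_rh\|_{2,G}\le C\sqrt\gamma\,\|\Pi_rh\|_{2,G}.$$

*Proof.* Define polynomials $m_\ell$ in the variables $y,u,v\in\mathbb C^n$ by
$$\sum_{i=1}^ny_ie^{u_iz+v_iz^2}=\sum_{\ell\ge0}m_\ell(y,u,v)\,z^\ell .$$
The following claim is proved in the Appendix.

**Claim 3.** *There are $r$ and $C$, depending only on $n$, such that for all $\ell>r$,*
$$|m_\ell|\le C^\ell\ell^{-\ell/2}\sum_{j\le r}K^{\ell-j}|m_j|,\qquad\text{where }K=\max_i\max\{|u_i|,|v_i|^{1/2}\}.$$

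Take $G=\mathcal N(0,I)$ and $N_i=\mathcal N(\mu_i,I+A_i)$. By Lemma 1(b), $|\mu_i|+\|A_i\|_F\le C\gamma$, and $h\in L^2(G)$ for small $\gamma$. Let $\hat h_\nu$ be the coefficients of $h$ in the orthonormal Hermite basis. For $t\in\mathbb C^d$, the Hermite generating function gives
$$\sum_\nu\hat h_\nu\frac{t^\nu}{\sqrt{\nu!}}=\mathbb E_G\big[h(x)\,e^{t^Tx-t^Tt/2}\big]=\sum_iy_i\,e^{\mu_i^Tt+t^TA_it/2}.$$
The homogeneous part of degree $\ell$ is $m_\ell(y,u,v)$, with $u_i=\mu_i^Tt$ and $v_i=t^TA_it/2$.

Let $t$ be a standard complex Gaussian vector, and take norms with respect to $t$. The monomials $t^\nu/\sqrt{\nu!}$ are orthonormal. So $\|m_\ell\|_2$ equals the norm of the degree-$\ell$ Hermite part of $h$. Hypercontractivity gives $\|K\|_s\le C\sqrt{s\gamma}$ for $s\ge4$, and $\|m_j\|_4\le C\|m_j\|_2$ for $j\le r$. By Claim 3 and the Cauchy–Schwarz inequality,
$$\|m_\ell\|_2\le C^\ell\ell^{-\ell/2}\sum_{j\le r}\big(C\sqrt{\ell\gamma}\big)^{\ell-j}\|m_j\|_4\le C^\ell\gamma^{(\ell-r)/2}\,\|\Pi_rh\|_{2,G}.$$
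Summing over $\ell>r$ proves the lemma for small $\gamma_0$. ∎

*Proof of Theorem 2.* Let $g=F/F(S)-F'/F'(S)$, a signed combination of $n=2k$ Gaussians. Take $r$ from Lemma 11 and $E$ from Lemma 5. Apply Lemma 2 to these Gaussians, with $L=4E$ and a small constant $\delta=\delta(k,\alpha)$. Grouping each Gaussian with a nearby member of the net, write $g=\sum_jh_jG_j$.

Let $P=\max_j\|\Pi_rh_j\|_{2,G_j}$. Lemmas 5 and 11 give
$$\|g1_S\|_1\ge\big(c\gamma^{1/4}-C\gamma^{1/2}\big)P\ge\tfrac c2\,\delta^{1/4}P,\qquad\|g\|_1\le2nP,$$
provided $\delta$, and hence $\gamma$, is small enough. By (1),
$$d_{\rm TV}(F,F')\le\|g\|_1\le C\|g1_S\|_1=2C\,d_{\rm TV}(F_S,F'_S).$$

For the sample bound we use a minimum distance estimator [Yat85]. Write $g=\sum_{i\le2k}s_ie^{Q_i}$, where the $Q_i$ are quadratic, $s_i=1$ for $i\le k$, and $s_i=-1$ otherwise. With $Q_*=\max_iQ_i$, define
$$\tilde g=e^{Q_*}\sum_is_i\,\varepsilon\big\lfloor e^{Q_i-Q_*}/\varepsilon\big\rfloor,\qquad U=\{\tilde g>0\}.$$
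Since $\int_Se^{Q_*}\le2$, we have $\int_S|g-\tilde g|\le4k\varepsilon$. Hence
$$F_S(U)-F'_S(U)\ge d_{\rm TV}(F_S,F'_S)-4k\varepsilon .$$

Membership of $x$ in $U$ is a fixed Boolean function of the $O(k^2/\varepsilon)$ inequalities $Q_i(x)-Q_j(x)\ge\log(l\varepsilon)$, for integers $1\le l\le1/\varepsilon$. These are linear in the $O(kd^2)$ coefficients of the $Q_i$. Counting the faces of a hyperplane arrangement shows that the class of all such $U$ has VC dimension $O(kd^2\log(2k/\varepsilon))$.

So, with probability $0.99$, the stated number of samples estimates every $F_S(U)$ within $\varepsilon$. Return any $F'$ that satisfies the hypothesis of the theorem and whose truncation matches these estimates within $\varepsilon$. The true mixture is one candidate. Then $d_{\rm TV}(F_S,F'_S)\le(4k+2)\varepsilon$. Apply the first part and rescale $\varepsilon$. ∎

## 5 Impossibility of Estimation with Too Little Surviving Mass

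A hypothesis on each component is necessary. The mixtures $\frac12\mathcal N(0,1)+\frac12\mathcal N(\pm t,1)$ both give $[-1,1]$ mass above $1/3$. As $t\to\infty$ their distance tends to $1/2$, while the distance between their truncations tends to $0$. Theorem 3 shows that cancellation among components creates a further obstacle.

*Proof of Theorem 3.* Let $\varphi$ be the standard normal density. For $b\in\{0,1\}$, put
$$f_b(x)=\varphi(x)\sum_{\substack{0\le j\le2k-1\\ j\equiv b\ (\mathrm{mod}\ 2)}}\binom{2k-1}je^{jx}.$$
The function $\varphi(x)e^{jx}$ is proportional to the density of $\mathcal N(j,1)$. So the normalizations $F^0,F^1$ are distinct mixtures of $k$ Gaussians of unit variance, and they depend only on $k$.

Let $S=[-a,a]$ with $a=C_k\alpha\le1$, where $C_k$ is large enough for both mixtures to satisfy the hypothesis of Theorem 1. We have $f_1-f_0=\varphi\cdot(e^x-1)^{2k-1}$ and $f_0\ge\varphi$. Hence $f_1/f_0=1+O_k(a^{2k-1})$ uniformly on $S$, and the same holds for $F_S^1/F_S^0$.

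It follows that $d_H(F_S^0,F_S^1)^2=O_k(\alpha^{4k-2})$. Distinguishing the two cases therefore takes $\Omega_k(\alpha^{-(4k-2)})$ samples. Any estimate with error below $\frac12d_{\rm TV}(F^0,F^1)$ distinguishes them. ∎

## A Missing Proofs from Sections 3 and 4

### Proof of Claim 1

We take $Z(0,r)=2r$ and use induction on $n$. We may assume $p_n\ne0$. Its zeros cut $[0,2\pi)$ into at most $2r+1$ intervals. On each of them,
$$\Big(\frac h{p_ne^{Q_n}}\Big)'=-\frac{\tilde h}{p_n^2e^{Q_n}}.$$
If $\tilde h\equiv0$, then by analyticity $h$ is a constant multiple of $p_ne^{Q_n}$, and has at most $2r$ zeros. Otherwise, Rolle's theorem shows that on each interval $h$ has at most one more zero than $\tilde h$. Adding the zeros of $p_n$, we may take $Z(n,r)=Z(n-1,2r+2)+4r+1$. ∎

### Proof of Claim 2

Constants here depend only on $r$. Write $a=p_n$, $b=p_0$, $u=Q_n'$ and $K=\|u\|$, and assume $a,b\ne0$. Regard trigonometric polynomials as Laurent polynomials in $z=e^{i\theta}$, so that a prime means $iz\,d/dz$. Since $u$ is real and has mean zero,
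$$u=zv(z)+\bar u_1z^{-1}+\bar u_2z^{-2},\qquad v(z)=u_1+u_2z,$$
where $|u_1|,|u_2|\le K$ and $\max_{|z|=1}|v|\ge K/2$.

Let $T\ge1$. The polynomials $z^ra$, $z^rb$ and $v$ have at most $4r+1$ roots in total. So some $z_0\in[T,2T]$ is at distance at least $T/(8r+4)$ from all of them. For every such root $\zeta$ and every $|w|=1$,
$$|w-\zeta|\le|z_0-\zeta|+3T\le C|z_0-\zeta| .$$
Factoring the three polynomials, we obtain
$$|a(z_0)|\ge cT^{-r}\|a\|,\qquad|b(z_0)|\ge cT^{-r}\|b\|,\qquad|u(z_0)|\ge cKT-2K .$$
Moreover, $a'/a=i\big(-r+\sum_\zeta z/(z-\zeta)\big)$, where the sum is over the roots of $z^ra$. Hence $|a'/a|\le C$ at $z_0$, and the same holds for $b$.

Choose $T=C'/\Delta$ with $C'$ large. Then $KT\ge C'\max\{1,K\}$, so $|u+a'/a-b'/b|\ge1+K$ at $z_0$. Since $\tilde p_0=ab\,(u+a'/a-b'/b)$,
$$|\tilde p_0(z_0)|\ge cT^{-2r}(1+K)\,\|a\|\,\|b\| .$$
Finally, $\tilde p_0$ has degree at most $2r+2$, so $|\tilde p_0(z_0)|\le CT^{2r+2}\|\tilde p_0\|$. Combining the last two bounds proves the claim. ∎

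### Proof of Claim 3

By Hilbert's basis theorem, the ideal of $\mathbb C[y,u,v]$ generated by all the $m_\ell$ is generated by $m_0,\dots,m_r$ for some $r=r(n)$. Fix a monic Gröbner basis $\{\Gamma_i\}$ of this ideal for the lexicographic order.

Give the $3n$ variables weights $R_1\gg R_2\gg\dots\gg R_{3n}\ge1$. For a polynomial $P$ with coefficients $P_\nu$, define $\|P\|_*=\sum_\nu|P_\nu|R^\nu$. Choose the weights so that the leading monomial of each $\Gamma_i$ has at least twice the norm of the rest of $\Gamma_i$.

Divide a member $P$ of the ideal by this basis. Each step subtracts $a$ times a monomial times some $\Gamma_i$, and cancels the current leading term. This lowers $\|\cdot\|_*$ by at least $|a|/2$. The process ends at $0$, so the numbers $|a|$ sum to at most $2\|P\|_*$. On the closed unit polydisc we therefore have
$$|P|\le2\|P\|_*\max_i|\Gamma_i|\le C\|P\|_*\sum_{j\le r}|m_j| .$$
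The last step holds because each $\Gamma_i$ is a fixed polynomial combination of $m_0,\dots,m_r$.

The polynomial $m_\ell$ has degree at most $\ell+1$ and nonnegative coefficients. Their sum is $n$ times the coefficient of $z^\ell$ in $e^{z+z^2}$, which is at most $n\,e^{\sqrt\ell+\ell}\ell^{-\ell/2}$. Thus $\|m_\ell\|_*\le C^\ell\ell^{-\ell/2}$. This proves the claim when $K=1$ and $\max_i|y_i|\le1$.

The general case follows by scaling, since $m_j$ is linear in $y$ and $m_j(y,Ku,K^2v)=K^jm_j(y,u,v)$. If $K=0$, both sides vanish. ∎
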